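\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\JB}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\hu}{\hat u}
\newcommand{\hth}{\hat\theta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\ini}{{\rm in}}

\title[Couette flow for the 3D Boussinesq system]{Asymptotic stability of the three-dimensional Couette flow for the Boussinesq system without thermal diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stably stratified Couette flow in $\mathbb T\times\mathbb R\times\mathbb T$ is nonlinearly asymptotically stable for the Navier--Stokes--Boussinesq system with no diffusion of the density. The result holds at every Reynolds number and every positive Richardson number, for perturbations that are small in the Gevrey-3 class with an arbitrary radius. The velocity fluctuation decays like $t^{-3}$ and the density scatters. The admissible size of the perturbation depends polynomially on the Reynolds number, and it is uniform both in the Stokes limit and in a diffusivity $0\le\kappa\le1$. As a consequence, the Stokes-transport equation approximates the density profile uniformly for all time. For $\kappa>0$ we also prove stability in Gevrey-$\frac1s$, $s<\frac13$, for perturbations of size $\kappa^{\frac{1-3s}{3-3s}}$, and in Sobolev spaces for perturbations of size $\kappa^{1/3}$.
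\end{abstract}
\maketitle

\section{Introduction}

We study the Navier--Stokes--Boussinesq system in $\Omega=\mathbb T\times\mathbb R\times\mathbb T\ni(X,Y,Z)$,
\begin{equation}\label{NSB}
\begin{cases}
R(\partial_tv+v\cdot\nabla v)-\Delta v+\nabla p=-\varrho e_2,\qquad \nabla\cdot v=0,\\
\partial_t\varrho+v\cdot\nabla\varrho=\kappa\Delta\varrho .
\end{cases}
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the density $\varrho$. The parameter $R>0$ is the Reynolds number and $\kappa\ge0$ is the diffusivity, that is, the inverse P\'eclet number. Our main interest is the case $\kappa=0$, the usual idealization for salt or sediment in water. Setting $R=\kappa=0$ gives the Stokes-transport equation.

For a homogeneous fluid, the stability theory of the three-dimensional Couette flow rests on dissipation, which eventually overcomes the lift-up effect \cite{BGM,WZ}. The same is true of the known results for \eqref{NSB} in three dimensions. Coti Zelati, Del Zotto and Widmayer \cite{CDW} treat a stable stratification when the viscosity and the diffusivity are equal. Chen and Zhang \cite{CZ} allow them to be comparable, on $\mathbb T\times\mathbb R^2$. A constant background density is considered in \cite{CWW,LLW}. In all these works the admissible size of the perturbation tends to zero with the diffusivity.

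When $\kappa=0$ the density perturbation does not decay, and it forces the fluid forever. Stability must then come from mixing, as in the inviscid damping theorem of Bedrossian and Masmoudi \cite{BM}. In two dimensions this was carried out by Masmoudi, Said-Houari and Zhao \cite{MSZ} in Gevrey-$\frac1s$, $s>\frac13$; see also \cite{SZZ2} for the Stokes-transport equation in a channel. The closest result in three dimensions is due to Sinambela, Zhao and Zi \cite{SZZ}. They neglect inertia ($R=\kappa=0$) and prove asymptotic stability in Gevrey-$\frac1s$, $s>\frac12$, using a weak damping induced by the stratification against the lift-up effect. They also suggest that Gevrey-3 is the natural limit for the regularity. To our knowledge, for the full system with $R>0$ and $\kappa=0$, not even global regularity near the three-dimensional Couette flow was known.

We consider the steady states
\[
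v_{\rm s}=(Y,0,0)^\top,\qquad \varrho_{\rm s}=-\gamma Y,\qquad p_{\rm s}=\tfrac12\gamma Y^2,
\]
whose Richardson number is $\gamma/R$. The perturbation $(U,\Theta,P)=(v-v_{\rm s},\varrho-\varrho_{\rm s},p-p_{\rm s})$ solves
\begin{equation}\label{pert}
\begin{cases}
R(\partial_tU+Y\partial_XU+U_2e_1+U\cdot\nabla U)-\Delta U+\nabla P=-\Theta e_2,\qquad\nabla\cdot U=0,\\
\partial_t\Theta+Y\partial_X\Theta+U\cdot\nabla\Theta-\kappa\Delta\Theta=\gamma U_2,\\
(U,\Theta)|_{t=0}=(U_\ini,\Theta_\ini).
\end{cases}
\end{equation}
For a function $F$ on $\Omega$, let $F_0$ be its average in the first variable and $\bar F$ its average in the first and third variables. Put $F_{\neq}=F-F_0$ and $\tilde F=F-\bar F$. We write $\JB t=1+|t|$ and
\[
\|F\|_{\cG^{\lambda,\sigma}}=\big\|e^{\lambda r^s}r^\sigma\hat F(\zeta)\big\|_{L^2(\mathbb Z\times\mathbb R\times\mathbb Z)},\qquad r=(1+|\zeta|^2)^{1/2}.
\]
For $s=0$ this is a Sobolev norm. Finally, let
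\begin{equation}\label{beta}
\beta=0\quad\text{if }\tfrac13\le s\le1,\qquad\qquad \beta=\frac{1-3s}{3-3s}\quad\text{if }0\le s<\tfrac13 ,
\end{equation}
with the convention that $\kappa^{0}=1$ also for $\kappa=0$. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $N_0$ with the following property. Given $0\le s\le1$ and $\lambda_\ini>\lambda_\infty\ge0$, there is $C=C(s,\lambda_\ini,\lambda_\infty)$ such that the statement below holds for every $K\ge2$, with $C_K=CK^{N_0}$.

Let
\[
0<R\le K,\qquad K^{-1}\le\gamma\le K,\qquad 0\le\kappa\le1,
\]
with $\kappa>0$ if $s<\frac13$. Suppose that $\nabla\cdot U_\ini=0$, that $\bar U_\ini=\partial_Y\psi_\ini$, and that
\begin{equation}\label{small}
\epsilon:=\|(U_\ini,\Theta_\ini,\psi_\ini)\|_{\cG^{\lambda_\ini,160}}\le C_K^{-1}\kappa^\beta .
\end{equation}
Then \eqref{pert} has a unique global solution in $C([0,\infty);H^{160})$. Define
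\[
\Phi(t,y)=\int_0^t\bar U(\tau,y)\,d\tau,\qquad 
\theta(t,x,y,z)=\Theta\big(t,\,x+ty+\Phi_1(t,y),\,y,\,z+\Phi_3(t,y)\big).
\]
For all $t\ge0$ we have
\begin{align}
\|\theta(t)\|_{\cG^{\lambda_\infty,5}}+\JB{\kappa^{1/3}t}\|\theta_{\neq}(t)\|_{\cG^{\lambda_\infty,5}}+\JB t^3\|\theta_0(t)-\bar\theta(t)\|_{\cG^{\lambda_\infty,5}}&\le C_K\epsilon,\label{thm1}\\
\JB t^{1/2}\|\bar U(t)\|_{L^2}+\JB t^3\|U(t)-\bar U(t)\|_{L^2}+\JB t^4\|(U_2)_{\neq}(t)\|_{L^2}&\le C_K\epsilon.\label{thm2}
\end{align}
If $\kappa=0$, there is $\theta_\infty\in\cG^{\lambda_\infty,5}$ such that
\begin{equation}\label{thm3}
\|\theta(t)-\theta_\infty\|_{\cG^{\lambda_\infty,5}}\le C_K\Big(\frac{\epsilon}{\JB t^2}+\frac{\epsilon^2}{\JB t}\Big).
\end{equation}
\end{theorem}

For $s\ge\frac13$, condition \eqref{small} does not involve $\kappa$ and does not degenerate as $R\to0$. We can therefore pass to the Stokes limit on the whole time axis.

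\begin{cor}\label{stokes}
Let $s\ge\frac13$ and $\kappa=0$. Fix $K$, $\gamma$ and the data as in Theorem \ref{main}, and let $\theta^R$ be the profile at Reynolds number $R$. There is $\theta^{\rm St}$ such that
\[
\lim_{R\to0}\ \sup_{t\ge0}\|\theta^R(t)-\theta^{\rm St}(t)\|_{\cG^{\lambda_\infty,0}}=0,
\]
and $\theta^{\rm St}(t,X-tY,Y,Z)$ is the density of a solution of \eqref{pert} with $R=\kappa=0$ and datum $\Theta_\ini$.
\end{cor}

In two dimensions the stratification can be dispensed with \cite{MSZ}. In three dimensions it cannot.

\begin{prop}\label{nec}
Let $R>0$, $\kappa=0$ and $\gamma\le0$, and take $U_\ini=0$, $\Theta_\ini=\epsilon e^{-Y^2}\cos Z$. There is no constant $C_K$ for which \eqref{thm1} and \eqref{thm2} hold along a sequence $\epsilon\to0$.
\end{prop}

\begin{rem}
No Miles--Howard condition is imposed: the Richardson number is any positive number. The bounds \eqref{thm1}--\eqref{thm3} pass to the limit in Corollary \ref{stokes}. For $\gamma=1$ and $s>\frac12$ this recovers the estimates of \cite[Theorem 1.1]{SZZ}.
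\end{rem}

\begin{rem}
The assumption on $\psi_\ini$ concerns only the low frequencies of the mean flow. For localized data it says that the perturbation has no net horizontal momentum. A condition of the same kind appears in \cite{MSZ}. For $s>0$ the Sobolev index $160$ can be absorbed into the radius.
\end{rem}

\begin{rem}
We do not prove that the index $s=\frac13$ or the exponent $\beta$ is optimal. The linear echo chains of Zillinger \cite{Z} indicate that Gevrey-3 cannot be improved when $\kappa=0$. The exponent \eqref{beta} is the one obtained by Bedrossian, Zhao and Zi \cite{BZZ} for a weakly collisional plasma. We have not optimized $N_0$. For $\kappa=1/R$ and large $R$, the result of \cite{CDW} allows much larger data in the range where it applies.
\end{rem}

\subsection{Notations}
We write $F\les F'$ if $F\le CK^{m}F'$, where $m$ is an absolute constant and $C$ depends only on $s,\lambda_\ini,\lambda_\infty$. The symbol $\approx$ has the corresponding meaning. A dot denotes a time derivative. For a frequency $\zeta=(k,\eta,\alpha)$ we set
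\[
\zeta_t=(k,\eta-kt,\alpha),\qquad L=|\zeta_t|,\qquad q=(k^2+\alpha^2)^{1/2},\qquad b=\frac{q}{L^2}.
\]
Integration in $\zeta$ includes summation in $k$ and $\alpha$. In convolutions we always write $\zeta=\zeta'+\zeta''$, and primes indicate the frequency at which a quantity is evaluated. Thus $L'=L(t,\zeta')$ and $\hth''=\hth(t,\zeta'')$. On a time interval $[0,T]$ we use the Chemin--Lerner type norms \cite{CL}
\[
[F]_p=\big\|\,\|F(\cdot,\zeta)\|_{L^p(0,T)}\big\|_{L^2_\zeta}.
\]
By Minkowski's inequality, $[F]_1\le\|F\|_{L^1_tL^2_\zeta}$ and $\|F\|_{L^\infty_tL^2_\zeta}\le[F]_\infty$.

\subsection{Main ideas}
The mean flow $\bar U=(\bar U_1,0,\bar U_3)^\top$ decays too slowly to be treated as an error. As in \cite{BM,MSZ} we follow it, here in both horizontal directions:
\[
(x,y,z)=\big(X-tY-\Phi_1(t,Y),\ Y,\ Z-\Phi_3(t,Y)\big).
\]
Let $\nabla_L=(\partial_x,\partial_y-t\partial_x,\partial_z)^\top$, $\Delta_L=\nabla_L\cdot\nabla_L$, and
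\[
h=\partial_y\Phi=(h_1,0,h_3)^\top,\qquad M=I+he_2^\top,\qquad G=M^{-1}M^{-\top}.
\]
Note that $M^{-1}=I-he_2^\top$. In the new coordinates $\partial_t+Y\partial_X+\bar U\cdot\nabla$ becomes $\partial_t$, the gradient becomes $M^{-\top}\nabla_L$, the divergence of $F$ becomes $\nabla_L\cdot(M^{-1}F)$, and $\Delta$ becomes $\nabla_L\cdot G\nabla_L$. We define $u(t,x,y,z)$ by
\[
\tilde U=Mu .
\]
Then $u_2=U_2$, $\bar u=0$, $\nabla_L\cdot u=0$, and $\tilde U\cdot\nabla$ becomes $u\cdot\nabla_L$. Since $\partial_y\bar U=\partial_th$, the fluctuating part of the momentum equation reads
\[
R\Big(M\partial_tu+u_2e_1+2u_2\partial_th+\big(u\cdot\nabla_L(Mu)\big)^{\sim}\Big)-\nabla_L\cdot G\nabla_L(Mu)+M^{-\top}\nabla_L\tilde P=-\tilde\theta e_2 .
\]
We multiply it by $M^\top$. Because $M^\top e_2=e_2$, this removes the variable coefficients from the pressure without putting any on the buoyancy. This matters because these two terms do not decay. With $\bar U=\partial_y\psi$, we arrive at the working system
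\begin{align}
&R(\partial_tu+u_2e_1)-\Delta_Lu+\nabla_L\tilde P=-\tilde\theta e_2+f,\qquad\nabla_L\cdot u=0,\label{equ}\\
&\partial_t\theta-\kappa\Delta_L\theta-\gamma u_2=g:=-u\cdot\nabla_L\theta+\kappa\nabla_L\cdot J,\qquad J=(G-I)\nabla_L\theta,\label{eqth}\\
&\partial_t\psi-R^{-1}\partial_y^2\psi=-Q,\qquad h=R\Big(\psi-\psi_\ini+\int_0^tQ\,d\tau\Big).\label{eqpsi}
\end{align}
Here $Q=\overline{u_2(u_1,0,u_3)^\top}+h\,\overline{u_2^2}$, the formula for $h$ follows from $\partial_th=\partial_y^2\psi$, and $f=f^{(1)}+f^{(2)}+f^{(3)}$ with
\begin{equation}\label{deff}
\begin{aligned}
f^{(1)}&=M^\top\nabla_L\cdot G\nabla_L(Mu)-\Delta_Lu-R(M^\top M-I)\partial_tu-Rh_1u_2e_2,\\
f^{(2)}&=-2Ru_2M^\top\partial_y^2\psi,\qquad\qquad f^{(3)}=-RM^\top\big(u\cdot\nabla_L(Mu)\big)^\sim .
\end{aligned}
\end{equation}

The dangerous term is $tu_2\partial_x\theta$, which is part of $u\cdot\nabla_L\theta$. The non-zero modes of $u_2$ produce echoes through it, and the zero mode of $u_2$ produces the lift-up effect. We do not use the resonant multipliers of \cite{BM,MSZ,SZZ}. Instead we borrow the two-level structure of the proofs of Landau damping \cite{MV,BMM}. The velocity is bounded in $L^2$ in time, while a stronger norm of the density may grow like $t^{3/2}$, as it does in \cite{SZZ}.

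In Landau damping this scheme closes because the field decays faster than any power. Here the streaks (the modes with $k=0$, $\alpha\neq0$) transport the density at speed $tu_2\approx t^{-2}$, and $t^{-2}\cdot t^{3/2}$ is not integrable. The main new tool is a multiplier $W$ that measures the density by the amount of velocity it will generate in the future. It allows us to treat the transport by streaks without a commutator, and it reduces echoes and lift-up to a single inequality, Lemma \ref{echo}. It also fits into an energy inequality at each frequency, so that inertia and diffusion are handled uniformly. Two further ingredients come from \cite{SZZ}: the damping of the streaks at rate $b^2$, and the use of norms in which time is integrated before frequency.

\section{Growth mechanism and construction of the weights}

We first record some elementary facts. Let $B=(1+q^2+\eta^2\JB t^{-2})^{1/2}$. Then
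\begin{align}
&L\le r+|k|t\le\JB tr,\quad |\dot L|\le|k|,\quad B\le r,\quad L\les\JB tB,\quad |B-B'|\le r'';\label{F1}\\
&\text{if }q\neq0:\quad 1\le q\le L,\quad b\le L^{-1},\quad B\les L,\quad |\hu_2|\le bL|\hu|;\label{F2}\\
&\text{if }k\neq0:\quad \JB t\les rL,\qquad\int_{\mathbb R}b^2dt\le\int_{\mathbb R}L^{-2}dt=\frac{\pi}{|k|q};\label{F3}\\
&\text{if }k=0,\ q\neq0:\quad L\approx r,\quad b\approx qr^{-2},\quad b\ge r^{-2}.\label{F4}
\end{align}
The bound on $\hu_2$ follows from $\zeta_t\cdot\hu=0$. The ratios $r/r'$, $q/q'$, $|k|/|k'|$ and their inverses are at most $2r''$ whenever they are finite and non-zero. Moreover,
\begin{equation}\label{F5}
(L/L')^{\pm1}\le2r'',\qquad (b/b')^{\pm1}\les r''^3\qquad\text{if }k=k',\ qq'\neq0 .
\end{equation}
Finally, if $k''\neq0$, then \eqref{F1}--\eqref{F3} give
\begin{equation}\label{null}
|\hu''\cdot\zeta'_t|\le q'|\hu''|+L'|\hu''_2|\les B'\Big(1+\frac{\JB tq''}{L''}\Big)|\hu''|\les r''^2B'|\hu''| .
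\end{equation}

\subsection{Construction of the time-dependent weights}
This paragraph is only a motivation. If inertia, diffusion and nonlinear terms are dropped, then $L|\hu|=b|\hth|$ and $\partial_t\hth=-\gamma b^2\hth$. For $k\neq0$ the function $b$ peaks at $t=\eta/k$. At that time the term $tu_2\partial_x\theta$ passes the amplitude of the mode $k$ to the mode $k-1$, multiplied by at most $\epsilon t\int b^2\les\epsilon t/k^2=\epsilon\eta/k^3$. The product of these factors can reach $\exp(C|\eta|^{1/3})$. If $\kappa>0$, the process stops at $t\approx\kappa^{-1/3}$.

Let $\mu=\frac12(\lambda_\ini-\lambda_\infty)$ and $\rho=\min\{r,n\}$. The cutoff $n\ge1$ only serves to make all norms finite, and no constant will depend on it. Define
\[
\Lambda(t,r)=\rho^s\Big(\lambda_\infty+\frac{\mu}{\JB t}+\frac{\mu}{(1+t\rho^{s-1})^{1/2}}\Big).
\]
The last term is modelled on the weight that Ionescu, Pausader, Wang and Widmayer \cite{IPWW} used to reach Gevrey-3 in Landau damping. One checks that
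\begin{equation}\label{Lam}
0\le r\partial_r\Lambda\le\Lambda\le\lambda_\ini\rho^s,\qquad -\partial_t\Lambda\ge\mu\rho^s\JB t^{-2}.
\end{equation}
In particular $\Lambda$ is nondecreasing and subadditive in $r$. We set
\[
A_m=r^me^{\Lambda},\qquad \|F\|_m=\|A_m\hat F\|_{L^2},\qquad A=A_{150}\Big(1+\frac{r^4}{\JB t}\Big),\qquad N=\JB t^{-3/2}AB .
\]
These weights are nonincreasing in time, and
\begin{align}
&A\les A'A_0'',\qquad A_m\les A_m'A_0''&&\text{if }r''\le r',\label{sub}\\
&A(\tau,\zeta)\le A(t,\zeta)\min\big\{1,\ \JB t(r^{-4}+\JB\tau^{-1})\big\}&&\text{if }\tau\ge t.\label{drop}
\end{align}
The main multiplier is defined by
\begin{equation}\label{defW}
W(t,\zeta)^2=\int_t^\infty A(\tau,\zeta)^2\,b(\tau,\zeta)^2\exp\Big(-\int_t^\tau b^2\Big)d\tau,\qquad\Gamma=\frac WA .
\end{equation}
It vanishes for $q=0$. Since $A$ is nonincreasing,
\begin{equation}\label{Wode}
0\le\Gamma\le1,\qquad\partial_t(W^2)=b^2(W^2-A^2)\le0 .
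\end{equation}
Decay will be measured with the weight
\[
D=(r^4+t)^3A_{25}\quad\text{if }k\neq0,\qquad\qquad D=(r^4+t)^3A_{10}\quad\text{if }k=0 .
\]

\subsection{Basic properties of the main multiplier}

\begin{lemma}\label{lemW}
Let $q\neq0$.
\begin{enumerate}
\item[(a)] If $k\neq0$, then $\Gamma^2\le\pi/(|k|q)$.
\item[(b)] If $k=0$ or $t\ge2r$, then $\Gamma^2\les\JB tb^2$.
\item[(c)] $\Gamma L\les\JB t$.
\item[(d)] If $k=k'$, $q'\neq0$ and $r''\le r'$, then $W\les W'A_3''$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{F3}.

(b) If $k=0$, then $b$ is constant in time. By \eqref{drop} and \eqref{F4},
\[
\Gamma^2\les\min\{1,\JB tr^{-4}\}^2+\JB t^2b^2\int_t^\infty\JB\tau^{-2}d\tau\les\JB tb^2 .
\]
If $k\neq0$ and $\tau\ge t\ge2r$, then $L(\tau)\approx|k|\tau$. Hence $\Gamma^2\le\int_t^\infty b^2\les tb(t)^2$.

(c) For $k=0$ use (b) and $bL\le1$. For $k\neq0$ we have $b(\tau)\le2/|\zeta|$ when $\tau\le|\zeta|/(2|k|)$. Splitting the integral at that time and using \eqref{drop} and \eqref{F3}, we find
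\[
\Gamma^2\les\JB t^2\int_0^\infty(r^{-8}+\JB\tau^{-2})b^2d\tau\les\JB t^2r^{-2}.
\]
Thus $\Gamma r\les\JB t$. By (a) we also have $\Gamma|k|\les1$, and $L\le r+|k|t$.

(d) For $\tau\ge t$ we have $A(\tau,\zeta)\les A(\tau,\zeta')A_0(t,\zeta'')$. If $k\neq0$, the exponential in \eqref{defW} lies in $[e^{-\pi},1]$, and \eqref{F5} gives the claim. If $k=0$ and $b\ge b'$, use \eqref{F5} and $e^{-b^2(\tau-t)}\le e^{-b'^2(\tau-t)}$. If $k=0$ and $b<b'$, write $W^2=\int_0^\infty A(t+\sigma b^{-2},\zeta)^2e^{-\sigma}d\sigma$ and use that $A$ is nonincreasing in time.
\end{proof}

The next lemma controls the exchange between different frequencies in $x$.

\begin{lemma}\label{echo}
Let $qq'\neq0$, $k\neq k'$, $r''\le r'$ and $3T^2\le n$. Put $H=1/L'+\JB tb'$. Then
\begin{align}
&\Gamma^2b^{-1}H\les r''\qquad\text{for }t\ge4r',\label{late}\\
&\big\|\JB t^{-3\beta}\,\Gamma H\big\|_{L^2(0,\min\{T,4r'\})}\les r''^5 .\label{early}
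\end{align}
\end{lemma}

\begin{proof}
Since $r\le2r'$, Lemma \ref{lemW}(b) gives $\Gamma^2b^{-1}\les tb$ for $t\ge4r'$. If $k'\neq0$, then $L'\ge t/2$, so $H\les q'/t$ and $tbH\les q'/q\les r''$. If $k'=0$, then $k\neq0$, so $tb\les q/t$ and $H\les t/r'$, while $q\le2r'$. This proves \eqref{late}.

We turn to \eqref{early}. The function $1/L'$ is bounded in $L^2(0,4r')$, by \eqref{F3} if $k'\neq0$ and by \eqref{F4} if $k'=0$. It remains to show that
\[
\mathcal I:=\int_0^{\min\{T,4r'\}}\JB t^{2-6\beta}\,\Gamma^2b'^2\,dt\les r''^{10}.
\]

\smallskip\noindent\textbf{Case 1: $k'=0$ (lift-up).} By Lemma \ref{lemW}(a) and \eqref{F4}, $\mathcal I\les r'^3q^{-1}q'^2r'^{-4}\le q'/q\les r''$.

\smallskip\noindent\textbf{Case 2: $k=0$.} By Lemma \ref{lemW}(b), \eqref{F3} and \eqref{F4}, $\mathcal I\les r'^3q^2r^{-4}/q'\le(r'/r)^3q/q'\les r''^4$.

\smallskip\noindent\textbf{Case 3: $kk'\neq0$ (echoes).} Let $t_*=4r''+|k'|q'$. By Lemma \ref{lemW}(a) and \eqref{F3}, the times $t\le t_*$ contribute
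\[
\les\frac{t_*^2}{|k|q\,|k'|q'}\les r''^2 .
\]
At the times $t>t_*$ with $|\eta'-k't|\ge t/4$ we have $\JB tb'\les q'/L'$. These times contribute $\les q'^2/(|k|q|k'|q')\les r''$.

There remain the resonant times, where $t>t_*$ and $|\eta'-k't|<t/4$. By \eqref{F3} it suffices to show that, at each of them,
\begin{equation}\label{goal}
\frac{t^{2-6\beta}\,\Gamma^2}{|k'|q'}\les r''^{10}.
\end{equation}
We have $r''\le t/4$ and $|k'|\le q'\le t$. Therefore
\[
\tfrac12|k'|t\le r\le3|k'|t\le3T^2\le n,\qquad|\eta-kt|\ge|k''|t-|\eta''|-|\eta'-k't|\ge t/2 .
\]
In particular $\rho=r$. Let $t_1=t+t/(4|k|)$ and $\delta=\Lambda(t,r)-\Lambda(t_1,r)\ge0$. On $[t,t_1]$ we have $L\ge t/4$. Splitting \eqref{defW} at $t_1$ and using \eqref{F3} gives $\Gamma^2\les q^2t^{-3}+k^{-2}e^{-2\delta}$. The first term contributes at most $q^2/(tq')\le(q/q')^2\les r''^2$ to \eqref{goal}. The second contributes at most the square of
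\[
a\,\frac{t^{1-3\beta}}{k'^2}\,e^{-\delta},\qquad\text{where }a=\frac{|k'|}{|k|}.
\]
Put $\xi=tr^{s-1}\approx t^s|k'|^{s-1}$. If $s<\frac13$, then $1-3\beta=\frac{2s}{1-s}$, so $t^{1-3\beta}/k'^2\approx\xi^{2/(1-s)}$. If $s\ge\frac13$, then $\xi^3\ge t^3r^{-2}\approx t/k'^2$. In both cases
\[
t^{1-3\beta}/k'^2\les\max\{1,\xi\}^3 .
\]
When $\xi\ge1$ we use the last term of $\Lambda$ and the relation $r^s=\xi r/t\approx\xi|k'|$:
\[
\delta\ge\mu r^s\Big((1+\xi)^{-1/2}-\big(1+\xi+\tfrac{\xi}{4|k|}\big)^{-1/2}\Big)\gtrsim\frac{r^s}{|k|\xi^{1/2}}\approx a\,\xi^{1/2}.
\]
Hence $a\max\{1,\xi\}^3e^{-\delta}\les a+a^{-5}\les r''^5$, which proves \eqref{goal}.
\end{proof}

\subsection{Linear estimates at a fixed frequency}
Here $f$ and $g$ are regarded as given, and Lebesgue norms are taken in $t\in(0,T)$. For $q\neq0$ the vectors
\[
n_1=q^{-1}(\alpha,0,-k)^\top,\qquad n_2=\frac Lq\Big(e_2-\frac{\eta-kt}{L^2}\zeta_t\Big)
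\]
form an orthonormal basis of $\zeta_t^\perp$, the classical Craya--Herring frame. We have $n_2\cdot e_2=bL$ and $|\dot n_2|\le1$. Write $\hu=\omega n_1+\phi n_2$, so that $\hu_2=bL\phi$. Then \eqref{equ} and \eqref{eqth} become
\begin{equation}\label{ode}
\begin{aligned}
R\big(\dot\phi+\dot LL^{-1}\phi\big)+L^2\phi&=-bL\hth+n_2\cdot\hat f,\\
R\dot\omega+L^2\omega&=-R\alpha L^{-1}\phi+n_1\cdot\hat f,\\
\partial_t\hth+\kappa L^2\hth&=\gamma bL\phi+\hat g .
\end{aligned}
\end{equation}

\begin{lemma}\label{lemu}
Let $q\neq0$ and $p\in\{2,\infty\}$. Let $w>0$ satisfy $w(t)\les\JB{t-\tau}^5w(\tau)$ for $\tau\le t$. Then
\[
\|wL^2\hu\|_{L^p}+R\|w\partial_t\hu\|_{L^p}\les w(0)r^2|\hu(0)|+\|wbL\hth\|_{L^p}+\|w\hat f\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Consider the scalar equation $R\dot\chi+L^2\chi=F$, and let $S(\tau,t)=R^{-1}\int_\tau^tL^2\ge(t-\tau)/K$. Since $|\dot L|\le\min L$, we have $(L(t)/L(\tau))^{\pm1}\le\JB{t-\tau}$. The Duhamel kernel that maps $wF$ to $wL^2\chi$ therefore satisfies
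\[
R^{-1}L(t)^2\frac{w(t)}{w(\tau)}e^{-S(\tau,t)}\les R^{-1}\min\{L(t),L(\tau)\}^2e^{-S(\tau,t)/2}.
\]
The integral of the right side in either variable is at most $2$. The contribution of $\chi(0)$ is $\les w(0)r^2e^{-t/(2K)}|\chi(0)|$. By Schur's test,
\[
\|wL^2\chi\|_{L^p}\les w(0)r^2|\chi(0)|+\|wF\|_{L^p}.
\]
The same argument applies to the weight $w/L$. We use it for $\chi=L\phi$ with the weight $w/L$, and then for $\chi=\omega$ with the weight $w$. The bound on $R\partial_t\hu$ follows from \eqref{ode}.
\end{proof}

\begin{lemma}\label{lemth}
Let $d_0=|\hu(0)|+|\hth(0)|$.
\begin{enumerate}
\item[(i)] Let $w>0$ be nonincreasing and put $w_*=(b^2w^2-\partial_t(w^2))^{1/2}$. If $|\hat g|\les g_1+g_2+\kappa^{1/2}Lg_3$, then
\begin{multline*}
\|w\hth\|_{L^\infty}+\|w_*\hth\|_{L^2}+\kappa^{1/2}\|wL\hth\|_{L^2}\\
\les w(0)d_0+\|wL^{-1}\hat f\|_{L^2}+\|wg_1\|_{L^1}+\|w^2w_*^{-1}g_2\|_{L^2}+\|wg_3\|_{L^2}.
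\end{multline*}
\item[(ii)] Let $k=0$ and $q\neq0$. Let $w>0$ satisfy $w(t)\le\JB{b^2(t-\tau)}^3w(\tau)$ for $\tau\le t$. If $|\hat g|\les g_1+g_2$, then
\[
\|w\hth\|_{L^\infty}\les w(0)d_0+\frac{\|w\hat f\|_{L^\infty}}{bL}+\frac{\|wg_1\|_{L^\infty}}{b^2+\kappa L^2}+\frac{\|wg_2\|_{L^2}}{b}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $\cE\approx R|\phi|^2+|\hth|^2$ and a constant $c\le1$, $c\gtrsim1$, such that
\begin{equation}\label{lyap}
\dot\cE+c(b^2+\kappa L^2)\cE\les L^{-2}|\hat f|^2+\cE^{1/2}|\hat g| .
\end{equation}
If $q=0$, then $\hu$, $\hat f$ and $b$ vanish, and we take $\cE=|\hth|^2$. If $q\neq0$, let
\[
\mathfrak m=\exp\Big(-2\int_0^t\mathbf 1_{\{L^2<2K\}}\frac{|\dot L|}{L}\,d\tau\Big),\qquad\cE_0=\mathfrak m\,\big(\gamma R|\phi|^2+|\hth|^2\big).
\]
Since $L\ge1$ has at most two intervals of monotonicity, $(2K)^{-2}\le\mathfrak m\le1$. The coupling terms cancel in $\dot\cE_0$. The term containing $\dot L/L$ is absorbed by $\dot{\mathfrak m}$ where $L^2<2K$, and by the viscous term elsewhere. Thus
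\[
\dot\cE_0+\mathfrak m\big(\gamma L^2|\phi|^2+2\kappa L^2|\hth|^2\big)\le2\gamma|\hat f||\phi|+2|\hat g||\hth| .
\]
For the cross term $\mathcal C=RbL^{-1}\operatorname{Re}(\phi\overline{\hth})$, equations \eqref{ode} give
\[
\dot{\mathcal C}=-b^2|\hth|^2+\gamma Rb^2|\phi|^2-\Big(1+R\kappa+\frac{4R\dot L}{L^3}\Big)bL\operatorname{Re}(\phi\overline{\hth})+\frac bL\operatorname{Re}\big(n_2\cdot\hat f\,\overline{\hth}+R\phi\overline{\hat g}\big).
\]
Hence $\dot{\mathcal C}+\frac12b^2|\hth|^2\les L^2|\phi|^2+L^{-2}|\hat f|^2+R|\phi||\hat g|$. We take $\cE=\cE_0+c_0\mathcal C$, with $c_0$ a small multiple of a negative power of $K$. Since $(b^2+\kappa L^2)R\les L^2$, this gives \eqref{lyap}.

To prove (i), multiply \eqref{lyap} by $w^2$ to get
\[
\partial_t(w^2\cE)+c\,(w_*^2+\kappa L^2w^2)\cE\les w^2L^{-2}|\hat f|^2+w^2\cE^{1/2}(g_1+g_2+\kappa^{1/2}Lg_3).
\]
Then integrate in time and use the H\"older and Young inequalities.

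In (ii), the rate $\nu=b^2+\kappa L^2$ is constant. By Duhamel's formula and the assumption on $w$,
\[
w^2\cE(t)\les w(0)^2d_0^2+\int_0^te^{-c\nu(t-\tau)/2}\Big(L^{-2}|w\hat f|^2+w\cE^{1/2}(wg_1+wg_2)\Big)d\tau .
\]
The exponential has $L^1$ norm $\les\nu^{-1}\le b^{-2}$ and $L^2$ norm $\les b^{-1}$, and the claim follows.
\end{proof}

\section{Main energy and bootstrap proposition}

Let $[0,T^*)$ be the maximal interval of existence (Appendix \ref{appB}). For $T<T^*$ we define the following quantities on $[0,T]$.

\smallskip\noindent\textbf{High norms:}
\begin{align*}
E_1&=[AL\hu]_2+R[AL^{-1}\partial_t\hu]_2+R^{1/2}[A\hu]_\infty+[W\hth]_\infty+[Ab\hth]_2+\kappa^{1/2}[WL\hth]_2,\\
E_2&=\sup_{t\le T}\|N\hth(t)\|_{L^2},\qquad\qquad E_3=[rA\hat\psi]_\infty+[rA\hat h]_\infty .
\end{align*}
\textbf{Intermediate norm:}
\[
E_4=[A_{45}\hth]_\infty+\kappa^{1/2}[A_{45}L\hth]_2 .
\]
\textbf{Lower norms:}
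\begin{align*}
E_5&=[D\hu]_\infty+R[DL^{-2}\partial_t\hu]_\infty+[DbL^{-1}\hth]_\infty,\\
E_6&=[\JB{\kappa^{1/3}t}A_8\hth_{\neq}]_\infty+\kappa^{1/2}[\JB{\kappa^{1/3}t}A_8L\hth_{\neq}]_2 .
\end{align*}
Let $E=E(T)=E_1+\dots+E_6$. We write $\vartheta=\theta_0-\bar\theta$ for the streak part of the density. Since $bL^{-1}\ge r^{-3}$ on the streaks,
\begin{equation}\label{decay}
[\JB t^3A_{10}\hu]_\infty+[\JB t^3A_{25}\hu_{\neq}]_\infty+[\JB t^3A_7\hat\vartheta]_\infty\les E_5 .
\end{equation}

\subsection{Bootstrap}

\begin{prop}\label{boot}
There is $C_*\ge1$, $C_*\les1$, such that if $3T^2\le n$ and $E\le1/C_*$, then
\[
E\le C_*\big(\epsilon+\kappa^{-\beta}E^2\big).
\]
\end{prop}

The proposition follows by combining, in this order, the estimates
\begin{align}
E_1&\les\epsilon+\kappa^{-\beta}E^2,&E_2&\les\epsilon+E_1,&&\label{e12}\\
E_3&\les\epsilon+E^2,&&&&\label{e3}\\
E_4&\les\epsilon+E^2,&E_5&\les\epsilon+E_4+E^2,&E_6&\les\epsilon+E_4+E_5+E^2 .\label{e456}
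\end{align}
The three lines are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}, under the hypotheses of the proposition.

\subsection{Proof of Theorem \ref{main}}
We may assume $\epsilon>0$. Fix $T_1<T^*$ and $n\ge3T_1^2$. By Appendix \ref{appB}, $E$ is continuous on $[0,T_1]$, and $E(0)\le C_*\epsilon$ after enlarging $C_*$. Suppose that $\epsilon\le\kappa^\beta/(16C_*^2)$. By Proposition \ref{boot}, $E\le4C_*\epsilon$ implies $E\le2C_*\epsilon$. Hence $E(T_1)\le2C_*\epsilon$.

This bounds $u,\theta,\psi,h$ in $H^{10}$ on $[0,T^*)$. Therefore $(U,\Theta)$ is bounded in $H^3$ on bounded time intervals, and $T^*=\infty$. Since $A_m\ge r^me^{\lambda_\infty\rho^s}$, letting $n\to\infty$ turns each bound on $\|\cdot\|_m$ into a bound in $\cG^{\lambda_\infty,m}$.

Estimate \eqref{thm1} now follows from the bounds on $E_4$ and $E_6$ and from \eqref{decay}. The change of coordinates preserves volume and $\tilde U=Mu$, so \eqref{decay} bounds $\|\tilde U\|_{L^2}$. For $k\neq0$, \eqref{F2} and \eqref{F3} give $|\hu_2|\les r^2\JB t^{-1}|\hu|$, which bounds $(U_2)_{\neq}$. For $\bar U=\partial_y\psi$ we use Duhamel's formula in \eqref{eqpsi}, together with $|\eta|e^{-t\eta^2/R}\les r\JB t^{-1/2}$ and $\|Q\|_{H^1}\les\epsilon^2\JB t^{-6}$. This proves \eqref{thm2}. Finally, if $\kappa=0$, then \eqref{eqth} gives
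\begin{equation}\label{dtth}
\|\partial_t\theta\|_5\les\|u\|_5+\JB t\|u\|_5\|\theta\|_6\les\epsilon\JB t^{-3}+\epsilon^2\JB t^{-2},
\end{equation}
and \eqref{thm3} follows by integration. \qed

\subsection{Proof of Corollary \ref{stokes}}
Estimate \eqref{hR} below gives $\|h\|_{H^{10}}\les R$. The bound on $E_5$ shows that $\nabla_L^2u$ and $R\partial_tu$ are bounded in $L^2$. Hence \eqref{deff} yields $\|f\|_{L^2}\les R$.

Let $\chi=\phi+bL^{-1}\hth$ and $\hat V=\omega n_1+\chi n_2$, so that $\hu=-bL^{-1}\hth\,n_2+\hat V$. By \eqref{ode},
\[
R\dot\chi+L^2\chi=n_2\cdot\hat f-R\dot LL^{-1}\phi+R\partial_t(bL^{-1}\hth).
\]
By \eqref{dtth} the right side is $O(R)$ in $L^2$, and so is the right side of the equation for $\omega$. Thus $\|V(t)\|_{L^2}\les e^{-t/R}+R$.

For two Reynolds numbers $R_1,R_2$, the difference $\delta=\theta^{R_1}-\theta^{R_2}$ vanishes at $t=0$ and solves
\[
\partial_t\delta+u^{R_1}\cdot\nabla_L\delta=(u^{R_1}-u^{R_2})\cdot(\gamma e_2-\nabla_L\theta^{R_2}).
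\]
Hence $\frac d{dt}\|\delta\|_{L^2}\les\JB t(\|\delta\|_{L^2}+\|V^{R_1}\|_{L^2}+\|V^{R_2}\|_{L^2})$. By Gronwall's lemma, $\theta^R$ is Cauchy in $C([0,T];L^2)$ as $R\to0$, for every $T$. By \eqref{dtth}, $\|\theta^R(t)-\theta^R(T)\|_{L^2}\les\JB T^{-1}$ for $t\ge T$, uniformly in $R$. So $\theta^R$ is Cauchy in $L^\infty(0,\infty;L^2)$, and by \eqref{thm1} also in $L^\infty(0,\infty;\cG^{\lambda_\infty,0})$. The limit solves \eqref{eqth} with $\kappa=0$ and $\hu=-bL^{-1}\hth\,n_2$, which is the Stokes law. \qed

\subsection{Proof of Proposition \ref{nec}}
Suppose that such a constant exists. By uniqueness, the solution does not depend on $X$. The energy identities for $\Theta$ and $V=(U_2,U_3)$ give
\[
\|\Theta(t)\|_{L^2}^2-\|\Theta_\ini\|_{L^2}^2=-\gamma\Big(R\|V(t)\|_{L^2}^2+2\int_0^t\|\nabla V\|_{L^2}^2d\tau\Big)\ge0 .
\]
On the other hand, $\partial_t\bar\Theta=-\partial_Y\overline{U_2\Theta}$ and $\bar\Theta(0)=0$. So \eqref{thm1} and \eqref{thm2} give $\|\bar\Theta\|_{H^{-1}}=O(\epsilon^2)$ and $\|\bar\Theta\|_{H^1}=O(\epsilon)$, uniformly in time. They also give $\|\Theta-\bar\Theta\|_{L^2}\to0$ as $t\to\infty$. By interpolation $\|\Theta_\ini\|_{L^2}=O(\epsilon^{3/2})$, which is false for small $\epsilon$. \qed

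\section{Main energy estimates}\label{sec4}

We prove \eqref{e12}. Splitting according to which factor has the higher frequency, we have $|\widehat{u\cdot\nabla_L\theta}|\les\mathbf R+\mathbf T$, with the reaction and transport terms
\[
\mathbf R(t,\zeta)=\int_{r''\le r'}|\hu'\cdot\zeta''_t|\,|\hth''|\,d\zeta',\qquad\mathbf T(t,\zeta)=\int_{r''\le r'}|\hu''\cdot\zeta'_t|\,|\hth'|\,d\zeta' .
\]
Below we split $\mathbf R=\mathbf R_1+\mathbf R_2$. For $q\neq0$ we apply Lemma \ref{lemth}(i) with
\[
w=W,\qquad g_1=\mathbf T+\mathbf R_1,\qquad g_2=\mathbf R_2,\qquad g_3=\kappa^{1/2}|\hat J| .
\]
By \eqref{Wode}, $w_*=Ab$. We then apply Lemma \ref{lemu} with $w=A/L$ and $p=2$; its right side involves exactly $Ab\hth$. Since $A$ is nonincreasing, we also have $R[A\hu]_\infty^2\les\epsilon^2+R[AL\hu]_2[AL^{-1}\partial_t\hu]_2$. Altogether,
\begin{equation}\label{E1}
E_1\les\epsilon+[AL^{-1}\hat f]_2+\kappa^{1/2}[W\hat J]_2+[W\mathbf R_1]_1+[A\Gamma^2b^{-1}\mathbf R_2]_2+[W\mathbf T]_1,
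\end{equation}
where only frequencies with $q\neq0$ occur on the right. We will use Young's inequality together with $\|A_m\hat F\|_{L^1_\zeta}\les\|A_{m+2}\hat F\|_{L^2_\zeta}$ without further comment.

\subsection{Inertia and the change of coordinates}
By Lemma \ref{prod}, every entry $a$ of $M-I$, $G-I$ or $M^\top M-I$ satisfies
\begin{equation}\label{coef}
[rA\hat a]_\infty\les E .
\end{equation}
By Lemma \ref{mult}(i), multiplication by $a$ therefore has norm $\les E$ for each of the weights $AL$, $A$, $AL^{-1}$. After expansion, every term of $f^{(1)}$ contains at least one such factor. Hence
\[
[AL^{-1}\hat f^{(1)}]_2\les E\big([AL\hu]_2+R[AL^{-1}\partial_t\hu]_2\big)\les E^2 .
\]
For $f^{(2)}$ we write $u_2\partial_y^2\psi=\partial_y^L(u_2\partial_y\psi)-\partial_y\psi\,\partial_y^Lu_2$, where $\partial_y^L=\partial_y-t\partial_x$. Lemma \ref{prod} gives the bound $[rA\hat\psi]_\infty[AL\hu]_2$. Writing $f^{(3)}$ in divergence form gives the bound $[A\hu]_2[A_2\hu]_\infty$. Thus
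\begin{equation}\label{ftop}
[AL^{-1}\hat f]_2\les E^2 .
\end{equation}
In $J$, let $\zeta''=(0,\eta'',0)$ be the frequency of $G-I$. Lemma \ref{lemW}(d) and \eqref{sub} give $W\les W'A_3''+A_0'A''$. Hence
\[
\kappa^{1/2}[W\hat J]_2\les E\kappa^{1/2}\big([WL\hth]_2+[A_2L\hth]_2\big)\les E^2 .
\]

\subsection{Reaction term}
Here $q'\neq0$, because $\bar u=0$. By \eqref{F2},
\[
|\hu'\cdot\zeta''_t|\le q''|\hu'|+L''|\hu_2'|\le\Big(\frac{q''}{L'}+b'L''\Big)L'|\hu'| .
\]
We divide the integral defining $\mathbf R$ into four parts. The first and third form $\mathbf R_2$. The second and fourth form $\mathbf R_1$.

\smallskip\noindent\textbf{Mean density: $q''=0$.} By \eqref{F5}, the bracket is $\les r''^4b$. So this part contributes $\les[AL\hu]_2[A_6\hth]_\infty\les E^2$ to $[A\Gamma^2b^{-1}\mathbf R_2]_2$.

\smallskip\noindent\textbf{Streaks: $k''=0$, $q''\neq0$.} The bracket is $\les r''$. By \eqref{decay}, the contribution to $[W\mathbf R_1]_1$ is
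\[
\les\int_0^T\|AL\hu\|_{L^2}\|\vartheta\|_3\,dt\les E^2 .
\]

\smallskip\noindent\textbf{Non-zero modes, long times: $k''\neq0$, $t\ge4r'$.} The bracket is at most $r''H$. By \eqref{late}, the contribution to $[A\Gamma^2b^{-1}\mathbf R_2]_2$ is $\les[AL\hu]_2[A_4\hth]_\infty\les E^2$.

\smallskip\noindent\textbf{Non-zero modes, short times: $k''\neq0$, $t<4r'$.} For fixed frequencies, \eqref{sub}, the Cauchy--Schwarz inequality and \eqref{early} give
\[
\int_0^{\min\{T,4r'\}}W\,r''H\,L'|\hu'||\hth''|\,dt\les\|A'L'\hu'\|_{L^2(0,T)}\ \sup_{t\le T}\JB t^{3\beta}A_6''|\hth''| .
\]
Since $3\beta\le1$, we have $\JB t^{3\beta}\le\kappa^{-\beta}\JB{\kappa^{1/3}t}$. The contribution to $[W\mathbf R_1]_1$ is therefore $\les\kappa^{-\beta}E_1E_6$. This is the only place where the factor $\kappa^{-\beta}$ appears.

\subsection{Transport term}
We claim that, for $r''\le r'$ and $q\neq0$,
\begin{equation}\label{tr}
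W|\hu''\cdot\zeta'_t|\les\JB t^{7/4}(W'+N')\,A_3''|\hu''| .
\end{equation}

\smallskip\noindent\textbf{Case 1: $k''\neq0$.} This follows from \eqref{null}, from $W\les A'A_0''$, and from $A'B'=\JB t^{3/2}N'$.

\smallskip\noindent\textbf{Case 2: $k''=0$, $q'\neq0$.} By Lemma \ref{lemW}(d) it suffices to bound $W'L'$. If $L'\le\JB t^{7/4}$, there is nothing to prove. Otherwise Lemma \ref{lemW}(c) gives $\Gamma'\les\JB t^{-3/4}$. Since $L'\les\JB tB'$, we get
\[
W'L'\les\JB t^{1/4}A'B'=\JB t^{7/4}N' .
\]

\smallskip\noindent\textbf{Case 3: $k''=0$, $q'=0$.} Now $k=0$ and $q\le r''$. Lemma \ref{lemW}(b) and $\Gamma\le1$ give $\Gamma\les(\JB tb^2)^{1/4}\les\JB t^{1/4}q^{1/2}r^{-1}$. Since $L'\le r'\les rr''$, we get $WL'\les\JB t^{1/4}A'A_2''\le\JB t^{7/4}N'A_2''$.

\smallskip
This proves \eqref{tr}. Together with \eqref{decay} it yields
\[
[W\mathbf T]_1\les\int_0^T\JB t^{7/4}\|u\|_5\big(\|W\hth\|_{L^2}+\|N\hth\|_{L^2}\big)dt\les E^2\int_0^\infty\JB t^{-5/4}dt\les E^2 .
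\]
All the terms in \eqref{E1} have now been estimated, and $E_1\les\epsilon+\kappa^{-\beta}E^2$.

\subsection{The growing norm of the density}
From \eqref{eqth}, \eqref{Lam} and $\nabla_L\cdot u=0$ we obtain, with all norms in $L^2_\zeta$,
\begin{multline}\label{top}
\frac12\frac d{dt}\|N\hth\|^2+\frac{3}{2\JB t}\|N\hth\|^2+\frac{\mu}{\JB t^2}\|\rho^{s/2}N\hth\|^2+\kappa\|NL\hth\|^2\\
\le\gamma\|N\hu\|\|N\hth\|+\kappa\|N\hat J\|\|NL\hth\|+|\mathbf{com}|,
\end{multline}
where $\mathbf{com}=\big(N(u\cdot\nabla_L\theta)-u\cdot\nabla_LN\theta,\ N\theta\big)_{L^2}$.

By \eqref{F2}, $\|N\hu\|\les\JB t^{-3/2}\|AL\hu\|$. We have $N\les N'A_1''$ if $r''\le r'$, and $N\les N'r'^{-2}\,r''A''$ if $r'\le r''$. So \eqref{coef} gives $\|N\hat J\|\les E\|NL\hth\|$.

In the commutator, suppose first that $u$ has the higher frequency $\zeta'$. The symbol is then bounded by
\[
(N+N'')L''\les N'A_1''\,\JB tr''\les\JB t^{-1/2}A'L'A_2'' .
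\]
This part is $\les\JB t^{-1/2}E\|AL\hu\|\|N\hth\|$.

Suppose next that $\theta$ has the higher frequency $\zeta'$. By \eqref{Lam}, $0\le\partial_r\log A\les\rho^s/r$. Hence
\[
|A-A'|\les A'A_1''\rho'^s/r' ,
\]
by the mean value theorem if $r''\le r'/2$, and directly from \eqref{sub} otherwise. With $|B-B'|\le r''$ and $B'\le r'$, this gives $|N-N'|\les N'A_1''\rho'^s/B'$. The symbol is therefore bounded by
\[
|N-N'|L'\les\JB t\,N'A_2''\,\rho^{s/2}\rho'^{s/2}.
\]
By \eqref{decay}, this part is $\les E\JB t^{-2}\|\rho^{s/2}N\hth\|^2$.

If $C_*$ is large enough, this last term and the term containing $J$ are absorbed by the left side of \eqref{top}. What remains on the right is $\les\JB t^{-1/2}\|AL\hu\|\|N\hth\|$. Using the second term on the left, we conclude that $\frac d{dt}\|N\hth\|^2\les\|AL\hu\|^2$. Thus $E_2\les\epsilon+E_1$.

\section{Energy estimates of the mean flow}\label{sec5}

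Consider $\overline{u\otimes u}$. At an output frequency with $q=0$ we have $r\le1+L'+L''\le3L'L''$. Hence \eqref{sub} and \eqref{decay} give
\[
\big[rA\,\widehat{\overline{u\otimes u}}\big]_1\les\int_0^T\|AL\hu\|_{L^2}\|A_2L\hu\|_{L^2}\,dt\les E\int_0^T\JB t^{-2}\|AL\hu\|_{L^2}\,dt\les E^2 .
\]
By Lemma \ref{prod} and $E_3\le1$, it follows that $[rA\hat Q]_1\les E^2$. The heat equation in \eqref{eqpsi} gives $|\hat\psi(t)|\le|\hat\psi_\ini|+\int_0^t|\hat Q|\,d\tau$. Since $A$ is nonincreasing in time, we obtain
\begin{equation}\label{hR}
[rA\hat\psi]_\infty+R^{-1}[rA\hat h]_\infty\les\epsilon+E^2 .
\end{equation}
This proves \eqref{e3}.

\section{Intermediate and lower energy estimates}\label{sec6}

\subsection{Estimate of $E_4$}
By interpolation, \eqref{decay} and the definition of $E_2$,
\[
\|u\|_{45}\le\|u\|_{10}^{3/4}\|u\|_{150}^{1/4}\les\JB t^{-9/4}\big(E+\|u\|_{150}\big),\qquad
\|\theta\|_{46}\le\|\theta\|_{45}^{1/2}\|\theta\|_{47}^{1/2}\les\JB t^{3/4}E .
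\]
Therefore
\[
\|u\cdot\nabla_L\theta\|_{45}\les\JB t\big(\|u\|_{45}\|\theta\|_3+\|u\|_2\|\theta\|_{46}\big)\les\JB t^{-5/4}E\big(E+\|u\|_{150}\big).
\]
The time integral of the right side is $\les E^2$, because $\|u\|_{150}$ is bounded by $E_1$ in $L^2(0,T)$. By Lemma \ref{prod} and \eqref{coef}, $\kappa^{1/2}[A_{45}\hat J]_2\les E^2$. Now Lemma \ref{lemth}(i) with $w=A_{45}$ and $g_2=0$, together with \eqref{ftop}, gives $E_4\les\epsilon+E^2$.

\subsection{Estimate of $E_5$}
By Lemma \ref{mult}(ii) and \eqref{coef}, the terms $f^{(1)}$ and $f^{(2)}$ contribute $\les EE_5$ to $[DL^{-2}\hat f]_\infty$. Since $D\le\JB t^3A_{37}$, the term $f^{(3)}$, written in divergence form, contributes $\les R[A_{37}\hu]_\infty[\JB t^3A_2\hu]_\infty\les E_1E_5$. Thus
\begin{equation}\label{flow}
[DL^{-2}\hat f]_\infty\les E^2 .
\end{equation}
Lemma \ref{lemu} with $w=DL^{-2}$ and $p=\infty$ now gives
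\[
E_5\les\epsilon+E^2+[DbL^{-1}\hth]_\infty .
\]
For $k\neq0$, \eqref{F3} shows that $DbL^{-1}\les A_{25}(r^{12}+t^3)qL^{-3}\les A_{37}$. These frequencies contribute $\les E_4$ to the last term.

For $k=0$ and $q\neq0$ we apply Lemma \ref{lemth}(ii) with $w=DbL^{-1}$. This weight is admissible because $b^2\ge r^{-4}$. The term containing $f$ is controlled by \eqref{flow}. We have
\[
g_0=-\nabla_L\cdot(u_{\neq}\theta_{\neq})_0-(u_2)_0\,\partial_y\bar\theta+\kappa\nabla_L\cdot J_0-\nabla_L\cdot(u_0\vartheta).
\]
We put the first three terms in $g_1$ and the last in $g_2$. In the four estimates below, the left sides are restricted to the streak frequencies.

For the first term, $wb^{-2}L=D/b\le\JB t^3A_{24}$. By Lemma \ref{prod} and \eqref{decay},
\[
[\JB t^3A_{24}\,\widehat{u_{\neq}\theta_{\neq}}]_\infty\les E_5E_4 .
\]
For the second, $wb^{-2}=DL/q$. By Lemma \ref{mult}(ii) and \eqref{F2},
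\[
[DLq^{-1}\,\widehat{u_2\partial_y\bar\theta}]_\infty\les E_4[DLq^{-1}\hu_2]_\infty\le E_4E_5 .
\]
For the third, $w(\kappa L^2)^{-1}\kappa L=DqL^{-4}$. By Lemma \ref{mult}(ii),
\[
[DqL^{-4}\hat J]_\infty\les E[DqL^{-3}\hth]_\infty\le EE_5 .
\]
For the fourth, $wb^{-1}L=D\le\JB t^3A_{22}$. Since $A_{22}\le Ab$ on the streaks,
\[
[\JB t^3A_{22}\,\widehat{u_0\vartheta}]_2\les[A_{22}\hu]_2[\JB t^3A_2\hat\vartheta]_\infty+[\JB t^3A_2\hu]_\infty[A_{22}\hat\vartheta]_2\les E_1E_5 .
\]
Hence $E_5\les\epsilon+E_4+E^2$.

\subsection{Estimate of $E_6$}
Let $\ell(t)=\JB{\kappa^{1/3}t}\le\JB t$. For $k\neq0$, equation \eqref{eqth} gives
\[
\tfrac12\partial_t|\ell A_8\hth|^2+\kappa|\ell A_8L\hth|^2\le\kappa^{1/3}\ell\,|A_8\hth|^2+\ell^2A_8^2|\hth|\,|\gamma\hu_2+\hat g| .
\]
We have $\kappa^{1/3}\ell\le2\kappa^{1/3}\mathbf 1_{\{\kappa t^3\le1\}}+2\kappa t^2$ and $t\les rL$. So the integral in $(t,\zeta)$ of the first term on the right is $\les E_4^2$. Consequently
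\[
E_6\les\epsilon+E_4+\kappa^{1/2}[\ell A_8\hat J_{\neq}]_2+\int_0^T\ell\,\big(\|u\|_8+\|u_{\neq}\cdot\nabla_L\theta\|_8+\|u_0\cdot\nabla_L\theta_{\neq}\|_8\big)dt .
\]
Since $J_{\neq}=(G-I)\nabla_L\theta_{\neq}$, the third term is $\les EE_6$. By \eqref{decay}, $\|u\|_8\les\JB t^{-3}E_5$. By \eqref{null},
\[
\|u_{\neq}\cdot\nabla_L\theta\|_8\les\|u\|_{10}\|\theta\|_9\les\JB t^{-3}E^2 .
\]
Finally, by interpolation,
\[
\ell\,\|u_0\cdot\nabla_L\theta_{\neq}\|_8\les\ell\,\JB t^{-2}E\,\|\theta_{\neq}\|_8^{1/2}\|\theta\|_{10}^{1/2}\les\ell^{1/2}\JB t^{-2}E^2\le\JB t^{-3/2}E^2 .
\]
Thus $E_6\les\epsilon+E_4+E_5+E^2$. This completes the proof of \eqref{e456} and of Proposition \ref{boot}. \qed

\appendix

\section{Product estimates}

\begin{lemma}\label{prod}
Let $w$ be $A$, $rA$, or $A_m$ with $0\le m\le150$. If $\frac1p=\frac1{p_1}+\frac1{p_2}=\frac1{p_3}+\frac1{p_4}$, then
\[
[w\,\widehat{F_1F_2}]_p\les[w\hat F_1]_{p_1}[A_2\hat F_2]_{p_2}+[A_2\hat F_1]_{p_3}[w\hat F_2]_{p_4}.
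\]
An additional weight on the left that depends only on $t$ may be attached to either factor in each term on the right. The same inequality holds in $L^2_\zeta$ at a fixed time.
\end{lemma}

\begin{proof}
By \eqref{sub}, $w\les w'A_0''+A_0'w''$. Apply H\"older's inequality in $t$ and Young's inequality in $\zeta$, and use that $r^{-2}\in L^2_\zeta$.
\end{proof}

\begin{lemma}\label{mult}
Let $a=a(t,y)$ and $\bar F=0$.
\begin{enumerate}
\item[(i)] For $|j|\le1$ we have $[AL^j\,\widehat{aF}]_2\les[rA\hat a]_\infty[AL^j\hat F]_2$.
\item[(ii)] For $|j|\le4$ and any $\chi=\chi(k,\alpha)\ge0$ we have $[\chi DL^j\,\widehat{aF}]_\infty\les[A_{43}\hat a]_\infty[\chi DL^j\hat F]_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frequency of $a$ is $\zeta''=(0,\eta'',0)$, so $(k,\alpha)=(k',\alpha')$. By \eqref{F5}, \eqref{sub} and $r^4+t\les(r'^4+t)r''^4$,
\[
AL^j\les L'^j\big(A'A_1''+A_0'\,r''A''\big)\quad\text{in (i)},\qquad\qquad DL^j\les D'L'^jA_{41}''\quad\text{in (ii)}.
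\]
We conclude as in Lemma \ref{prod}.
\end{proof}

\section{Local well-posedness}\label{appB}

In the coordinates $(X-tY,Y,Z)$, system \eqref{pert} is the Boussinesq system with $\nabla$ replaced by $\nabla_L$, plus linear terms of order zero. Its coefficients depend only on $t$. The classical energy method \cite[Chapter 3]{MB} therefore applies for each $R>0$ and $\kappa\ge0$. It gives a unique maximal solution $(U,\Theta)\in C([0,T^*);H^{160})$, and if $T^*<\infty$, then $\|(U,\Theta)(t)\|_{H^3}$ is unbounded as $t\to T^*$.

We define $\psi$ by the heat equation in \eqref{eqpsi} with datum $\psi_\ini$. Then $\partial_y\psi=\bar U$, by uniqueness for the heat equation. The equations show that
\[
u,\ \theta,\ \psi,\ h\in C^1([0,T^*);H^{157})\cap C^2([0,T^*);H^{150}).
\]
For finite $n$ the factor $e^\Lambda$ is bounded, so all our weights are of Sobolev type. The regularity above then justifies the computations of the paper. If $F\in C^1([0,T];H^m)$, then
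\[
\sup_{t\le T}r^m|\hat F|\le r^m|\hat F(0)|+\int_0^Tr^m|\partial_t\hat F|\,dt\in L^2_\zeta .
\]
By dominated convergence, $E(T)$ is finite and continuous in $T$. At $t=0$ we have $h=0$ and $\Lambda\le\lambda_\ini r^s$, and \eqref{ode} gives $R|\partial_t\hu|\les r^2|\hu|+|\hth|+|\hat f|$. Hence $E(0)\les\epsilon$ when $\epsilon\le1$, uniformly in $n$.

\end{document}
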